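\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorema}{Theorem 1}
\newtheorem*{theoremb}{Theorem 2}
\newcommand{\sG}{{}^*G}
\newcommand{\hK}{\widehat K}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Deciding first-order properties in torsion-free hyperbolic groups in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a torsion-free word-hyperbolic group, and let $\varphi$ be a first-order formula in the language of groups, possibly with constants from $G$. It is shown that there is an algorithm that decides in time $O(n)$ whether a tuple of words of total length $n$ satisfies $\varphi$ in $G$. A second algorithm, also running in linear time, finds a common solution of an arbitrarily long list of instances of any fixed system of equations. The algorithms depend on the group and the formula, and are not practical.
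\end{abstract}

\section{Introduction}

In \cite{EH}, Epstein and Holt solve the conjugacy problem in a word-hyperbolic group in linear time. Buckley and Holt \cite{BH} do the same for lists of elements, improving a quadratic algorithm of Bridson and Howie \cite{BrH}. In each case the question is whether the input satisfies one particularly simple formula, and the method is specific to that formula.

The purpose of this paper is to show that, in the absence of torsion, \emph{every} formula can be decided in linear time, whatever the number of unknowns or of alternations of quantifiers.

Solvability of equations in torsion-free hyperbolic groups is decidable by work of Rips and Sela \cite{RS95}, and Ciobanu and Elder \cite{CE} describe the solutions in polynomial space. When the equation is part of the input, the problem is NP-hard even for quadratic equations \cite{KMTV}, so it is necessary to fix the formula. Kharlampovich and Myasnikov \cite{KMd} give a decision procedure for the full first-order theory, and Debruille \cite{De} proves that positive formulas have witnesses of linear length, which yields exponential time for those formulas. We know of no published polynomial bound for a general formula.

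The main result is:

\begin{theorema}
Let $G$ be a torsion-free word-hyperbolic group with finite generating set $X$, and let $\varphi(p_1,\dots,p_k)$ be a first-order formula with constants from $G$. There is an algorithm that, given $k$ words in $X^{\pm1}$ of total length $n$, decides in time $O(n)$ whether they satisfy $\varphi$ in $G$.
\end{theorema}

For example, one can decide in linear time whether an element is a commutator, or a value of any other fixed word, and whether some endomorphism of $G$ takes one given element to another.

Lists of unbounded length can also be handled. Call a formula \emph{Diophantine} if it is a system of equations preceded by existential quantifiers.

\begin{theoremb}
Let $G$ be as in Theorem 1 and let $\theta(x,y)$ be a Diophantine formula in tuples $x,y$. There is an algorithm that, given any list $a_1,\dots,a_m$ of tuples of words, either finds $g$ such that $\theta(g,a_i)$ holds for all $i$ or determines that there is none. It also returns a sublist of bounded size that has the same set of common solutions. The running time is linear in the size of the input.
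\end{theoremb}

The formula $x^{-1}y_1x=y_2$ gives the conjugacy problem for lists. By Theorem 1, any fixed first-order question about the set of common solutions can be answered within the same time bound.

Running times refer to the RAM model used in \cite{EH,BH}. The algorithms are obtained by a compactness argument, and we do not give a procedure for constructing them from $G$ and $\varphi$.

We rely on two deep results, namely quantifier elimination and the equationality of Diophantine sets. The first reduces Theorem 1 to deciding whether a fixed system of equations, with the input as coefficients, has a solution outside a fixed Diophantine set. Section \ref{s:twist} shows that, once the Diophantine set has been suitably modified, such a solution may be twisted along splittings without harm.

We use twists to make the solution a product of boundedly many subwords of words that have already been computed. Long overlaps between these subwords can be found by string matching (Section \ref{s:comp}), and what remains unknown is a collection of subgroups at a much smaller scale. Section \ref{s:main} repeats this step. The process stops because a finitely generated group cannot contain an infinite descending sequence of scales (Section \ref{s:scales}). Periodic overlaps leave some exponents undetermined. These are carried along as free variables and removed at the end.

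Several ideas are borrowed. The shortening argument is that of Rips and Sela \cite{RS94}, applied here in a coned-off metric. Over free groups, the cut equations of \cite{KM05} describe solutions by subwords in a related way. Proposition \ref{p:inv} is a uniform relative of the generalised Merzlyakov theorems of \cite{Se2,KM05}, and its treatment of exponents follows Bulitko's lemma on periodicity. The group $\hK$ of Section \ref{s:comp} is modelled on Lyndon's exponential completion.

\section{Notation}

Both theorems are elementary for cyclic groups, so assume that $G$ is not cyclic. Let $d$ be the word metric and $|g|=d(1,g)$. Write $\ell(g)$ for the length of a shortest conjugate of $g$, and $Z(g)$ for its centraliser. For $g\ne1$ the group $Z(g)$ is infinite cyclic and malnormal, and its generators are called \emph{primitive}. An \emph{axis} of $g$ is a geodesic joining its two fixed points at infinity.

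The following standard facts hold for $g\neq1$, with constants depending only on $G$ and $X$. The length $|g^k|$ is at least a constant multiple of $k$. A geodesic $[x,gx]$ passes within bounded distance of the axis of $g$. If the axes of $g$ and $g'$ fellow travel for more than a constant times $\ell(g)+\ell(g')$, then $g$ and $g'$ commute. We also use the \emph{big powers property} \cite{Ol}: an equation in one variable that is satisfied by infinitely many elements of $Z(g)$ is satisfied by all of them.

Fix a non-principal ultrafilter on $\mathbb N$, and let $\sG$ be the ultrapower of $G$. The notation above extends to $\sG$, with values in the ultrapower ${}^*\mathbb Z$. In particular $Z(g)=\{\rho^e:e\in{}^*\mathbb Z\}$ for a primitive $\rho$. An object is \emph{internal} if it is given by a sequence of ordinary (\emph{standard}) objects. Write $a=O(b)$ if $a\le Cb$ for some standard $C$, write $a\ll b$ if $Ca<b$ for all standard $C$, and write $a\asymp b$ if $a=O(b)$ and $b=O(a)$. Points are \emph{close} if their distance is finite. We use the saturation of $\sG$: countably many internal conditions have a common solution if every finite set of them does.

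A \emph{limit group} is a finitely generated subgroup of $\sG$. A subgroup is \emph{elliptic} in a tree if it fixes a point, and a splitting is \emph{relative} to a family of subgroups if they are all elliptic in its Bass--Serre tree.

\section{Actions on trees}

\subsection{Results on the first-order theory}

The group $G$ is equationally Noetherian, and abelian subgroups of limit groups are finitely generated \cite[Section 1]{Se7}; see also \cite{WR}. Thus, for finitely generated $L$, the set $\Hom(L,G)$ is defined by finitely many equations, and every homomorphism $L\to\sG$ is given by a sequence in $\Hom(L,G)$. Also, $L$ has only countably many quotients that are limit groups, and every sequence of epimorphisms between limit groups stabilises. We call the last fact the \emph{chain condition}.

The next result is the form of Sela's quantifier elimination \cite{Se7} given by Kharlampovich and Myasnikov.

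\begin{proposition}[{\cite[Theorem 21]{KM13}}]\label{p:qe}
Every formula with constants is equivalent in $G$ to a Boolean combination of formulas $\exists x\,(U(p,x)\wedge\neg D(p,x))$, where $U$ is a system of equations and $D$ is Diophantine.
\end{proposition}

\begin{proposition}[{\cite[Theorem 2.1 and the proof of Theorem 5.2]{Se8}}]\label{p:eq}
For a Diophantine formula $D(x,y)$, there is a bound on the length of strictly decreasing chains $D(G,a_1)\supset D(G,a_1)\cap D(G,a_2)\supset\cdots$.
\end{proposition}

Finite unions of Diophantine sets are Diophantine \cite[Section 2]{KM13}.

\begin{proposition}[{\cite[Theorem 1.4]{De}}]\label{p:lin}
For a system of equations $U(p,x)$ there is a constant $C$ such that, whenever $U(p,x)$ has a solution $x$ in $G$, it has one of length at most $C(1+|p|)$.
\end{proposition}

\subsection{Coning off subwords}

For a finite set $W$ of geodesic words, let $d_W$ be the word metric defined by $X$ together with all subwords of words in $W$. A $d$-geodesic between $d_W$-adjacent points has bounded $d_W$-diameter. So, by \cite[Corollary 2.4]{KR}, the metric $d_W$ is hyperbolic, and $d$-geodesics are at bounded Hausdorff $d_W$-distance from $d_W$-geodesics with the same endpoints. The constants do not depend on $W$.

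Now let $W$ be given by a sequence of such sets, let $o\in\sG$, and let $\lambda$ be infinite. The points at $d_W$-distance $O(\lambda)$ from $o$, with distance the standard part of $d_W/\lambda$, define an $\mathbb R$-tree. We call it the \emph{cone} at scale $\lambda$, and say that it is \emph{ordinary} if $W$ is empty. The elements that move $o$ by $O(\lambda)$ act on the cone.

\begin{lemma}\label{l:cone}
If $g\ne1$ acts on a cone and fixes a point, then its fixed set is a line $\Lambda_g$, the image of its axis. The stabiliser of $\Lambda_g$ centralises $g$ and acts on $\Lambda_g$ by translations. If $\Lambda_g$ and $\Lambda_{g'}$ share an arc, then $g$ and $g'$ commute, and the lines are equal.
\end{lemma}

\begin{proof}
If $g$ fixes the image of $x$, then $[x,gx]$ has $d_W$-diameter $\ll\lambda$. This geodesic passes close to the axis, so the image of $x$ lies on $\Lambda_g$. Since $g$ acts on this line as a translation, it fixes the whole line.

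Suppose that $\Lambda_g$ and $\Lambda_{g'}$ share an arc. By thinness of quadrilaterals in the metric $d$, the two axes fellow travel in that metric along a segment whose image is an arc. Let $x$ map to the middle of this arc. For standard $j$, applying $g^{\pm j}$ and $g'^{\pm1}$ does not move $x$ in the cone, so these elements move it along the segment, acting as translations up to bounded error. Hence $d(x,[g^j,g']x)$ is bounded independently of $j$. Two of these commutators are therefore equal, so $g'$ commutes with a non-trivial power of $g$, and hence with $g$. The remaining assertion follows from malnormality of $Z(g)$.
\end{proof}

\begin{lemma}\label{l:rips}
Let a non-abelian limit group $H$ act on a cone without a fixed point, with minimal subtree $T$. Then point stabilisers are finitely generated, and one of the following holds.
\begin{enumerate}
\item $H$ splits freely relative to its elliptic subgroups.
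\item $T$ is a finite graph of actions with simplicial, axial and surface components. Simplicial edges and axial components have non-trivial pointwise stabilisers, while arcs in surface components have trivial stabilisers.
\end{enumerate}
In Case 2, $H$ is a finite graph of groups with infinite abelian edge groups, whose vertex groups are point stabilisers, abelian groups and the groups of the surfaces. Every elliptic subgroup is then conjugate into one of finitely many point stabilisers.
\end{lemma}

\begin{proof}
Suppose that Case 1 fails. The Grushko decompositions relative to an increasing sequence of families stabilise, so $H$ is freely indecomposable relative to finitely many finitely generated elliptic subgroups. By Lemma \ref{l:cone}, tripod stabilisers are trivial, and an arc with non-trivial stabiliser has the same stabiliser as its subarcs. Guirardel's theorem \cite[Theorem 5.1]{Gu08} now gives the graph of actions. A trivial stabiliser of an edge or axial component would give Case 1.

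In Case 2 the edge groups are finitely generated, so the vertex groups are too. In Case 1, finite generation of point stabilisers follows by induction on the rank of $H$.
\end{proof}

We shall use the following standard observation. Suppose that a maximal abelian subgroup $A$ of $H$ acts with kernel $A_0\ne1$ on an axial component, or on its axis in a splitting over non-trivial abelian groups. Cutting off that component, or the subtree of edges with stabiliser in $A$, gives
\begin{equation}\label{e:ab}
H=H'*_{A_0}(A_0\times\mathbb Z^k),
\end{equation}
where all elliptic subgroups are conjugate into $H'$. Here $k\ge1$, and $k\ge2$ in the axial case.

\subsection{Bounding the number of scales}\label{s:scales}

Sela states a closely related finiteness result in \cite{Se9}. We give a proof of the form that we need.

\begin{proposition}\label{p:scales}
No limit group contains elements $u_1,u_2,\dots$ with $\ell(u_1)\gg\ell(u_2)\gg\cdots$.
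\end{proposition}

\begin{proof}
Suppose otherwise, and call a limit group \emph{deep} if $\ell$ takes infinitely many of the values $\ell(u_i)$ on it. A deep group is non-abelian, since commuting elements of different scales are linearly independent. By the chain condition there is a deep group $L$ such that every homomorphism $L\to\sG$ with deep image is injective. No proper retract of $L$ is deep, so \eqref{e:ab} gives:
\begin{itemize}
\item[$(\dagger)$] $L$ has no free splitting relative to a deep subgroup. In any splitting of $L$ over abelian groups relative to a deep subgroup, all non-cyclic abelian subgroups are elliptic.
\end{itemize}

We construct deep subgroups $L=L_0\ge L_1\ge\cdots$. Let $T_j$ be the minimal subtree for $L_j$ in the ordinary cone based at a point of least displacement for its generators, at the scale of that displacement. Apply Lemma \ref{l:rips}. In Case 1 let $L_{j+1}$ be a deep free factor, and in Case 2 let it be a deep point stabiliser.

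Let $\beta$ denote the first $L^2$-Betti number, which is finite for finitely generated groups. It is additive over the vertex groups of a graph of groups with infinite abelian edge groups, and $\beta(A*B)=\beta(A)+\beta(B)+1$ for infinite $A,B$; see \cite{CG}. A surface with negative Euler characteristic has $\beta\ge1$. So $\beta(L_j)$ is non-increasing, and it drops by at least $1$ whenever Case 1 holds or $T_j$ has a surface component. After discarding finitely many $L_j$ and renumbering, we may assume that neither happens.

By Proposition \ref{p:lin}, the inclusion of $L_j$ extends to a homomorphism $L\to\sG$ whose image acts on the cone containing $T_j$. This homomorphism is injective, since its image is deep. Let $T_j'\supset T_j$ be the minimal subtree for $L$. As $L_{j+1}$ is elliptic, $T_j'$ is a graph of actions, and by \eqref{e:ab} it has no axial component. Every arc of $T_j$ has a subarc with non-trivial stabiliser, so $T_j$ lies in the simplicial part of $T_j'$. If $c\ne1$ is elliptic in $T'_j$, then its centraliser in $L$ fixes $\Lambda_c$ pointwise. Otherwise $\Lambda_c$ would lie in the simplicial part, contrary to $(\dagger)$.

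Collapse everything outside the $L$-translates of $T_j$ to obtain a simplicial $L$-tree $\Delta_j$. By the last remark its edge groups are maximal abelian in $L$, and the edge groups of $T_j$ are maximal abelian in $L_0$.

Let $i<j$. Each edge group of $\Delta_j$ meets a conjugate of $L_j$ non-trivially, and $L_j$ is elliptic in $\Delta_i$. So the cyclic edge groups of $\Delta_j$ are elliptic in $\Delta_i$, and by $(\dagger)$ so are the others. Hence $\Delta_j$ has a refinement that maps equivariantly onto $\Delta_i$, in which $L_{j+1}$ is elliptic. Suppose that an edge group of $\Delta_i$ is not elliptic in $\Delta_j$. It is then cyclic, so an edge of the refinement that maps over this edge has trivial stabiliser. This contradicts $(\dagger)$.

We can therefore refine $T_0$ by $T_1$ at the vertex fixed by $L_1$, then by $T_2$, and so on. After $j$ steps we have a minimal $L_0$-tree $R_j$ with maximal abelian edge groups. Erase its vertices of valence two. The length functions of $R_0,\dots,R_j$ are linearly independent, and they lie in the span of those of the one-edge collapses of $R_j$. So $R_j$ has more than $j$ orbits of edges. Replacing the fixed tree of each edge group by a star gives a minimal $2$-acylindrical tree with at least half as many orbits of edges, again with vertices of valence two erased. For large $j$ this contradicts acylindrical accessibility \cite{We}, which bounds this number in terms of the rank of $L_0$.
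\end{proof}

\section{Twisting Diophantine sets}\label{s:twist}

Let $L$ be a limit group and $P$ a subgroup. In this section a \emph{splitting} is a decomposition $L=A*_CB$ or $L=A*_C$ with $P\le A$ and $C$ abelian, together with a chosen element $1\ne c\in C$. In the second case the stable letter $t$ satisfies $t^{-1}Ct\le A$.

Let $f$ be a homomorphism from $L$ to $G$ or $\sG$ with $f(c)\ne1$, and let $z\in Z(f(c))$. The \emph{twist} $f_z$ agrees with $f$ on $A$, and sends $b\in B$ to $zf(b)z^{-1}$, or $t$ to $zf(t)$. The \emph{Dehn twist} $\tau\in\mathrm{Aut}(L)$ satisfies $f\tau=f_{f(c)}$.

Let $\cS$ be a finite set of splittings. A member of $\cS$ is \emph{crossed} if its element $c$ is hyperbolic in another member whose edge group is maximal abelian. An \emph{$m$-move} is a twist $f\mapsto f_z$ along a member of $\cS$, where $z$ is required to be an $m$th power unless that member is crossed. These moves fix $f|_P$, and they partition $\Hom(L,G)$ into \emph{$m$-orbits}.

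Given $\iota:L\to M$ with $M$ finitely generated, put $D_M=\{F\iota:F\in\Hom(M,G)\}$. A subset of $\Hom(L,G)$ is \emph{Diophantine} if it is a finite union of such sets.

\begin{proposition}\label{p:inv}
Given $\cS$ and a Diophantine set $D\subset\Hom(L,G)$, there are $m\ge1$ and a Diophantine set $D'$ such that:
\begin{enumerate}
\item $D'$ is a union of $m$-orbits;
\item every $m$-orbit contained in $D$ is contained in $D'$;
\item every injective homomorphism in ${}^*D'$ lies in ${}^*D$.
\end{enumerate}
\end{proposition}

Call a limit group $M$, with a map $\iota:L\to M$, \emph{adapted} to a splitting if either $\iota(c)=1$, or $M$ can be embedded in $\sG$ so that the following holds. The map $\iota$ is a twist $h_z$, all elements of $h(L)$ have length $\ll|z|$, and all elements of $M$ have length $O(|z|)$.

\begin{lemma}\label{l:deform}
If $M$ is adapted to a splitting, then there is $m\ge1$ such that $D_M$ is invariant under twists by $m$th powers along it. If $\iota$ is injective, $M$ is adapted to every member of $\cS$, and the splitting is crossed, then we may take $m=1$.
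\end{lemma}

\begin{proof}
If $\iota(c)=1$ then no twist is defined on $D_M$, so assume otherwise, and omit $\iota$ from the notation. Let $M$ act on the ordinary cone at scale $|z|$, based at the image $o$ of $1$. Then $A$ fixes $o$, and either $B$ fixes $zo$ or $to=zo$. The unit arc $e=[o,zo]$ lies in $\Lambda=\Lambda_c$. Orient the $M$-translates of $\Lambda$ equivariantly, so that $e$ is positive. Distinct translates share at most a point.

Choose a finite generating set of $M$, containing generators of $A$ and of $B$ or $\langle t\rangle$, such that $\Hom(M,G)$ is defined by finitely many relations $gg'=g''$ between generators. Each relation gives a tripod with ends $o,go,g''o$. At most one translate of $\Lambda$ meets two of its legs in arcs; call this translate \emph{exceptional}. Let $V$ consist of $1$ and the lengths of the intersections of the exceptional translates with the sides of their tripods. Choose an additive map $\pi:\mathbb R\to\mathbb Q$ with $\pi(1)=1$, and $m\ge1$ with $m\pi(V)\subset\mathbb Z$. An oriented arc of signed length $s$ in a translate of $\Lambda$ is given weight $m\pi(s)$ if $|s|\in V$, and weight $0$ otherwise.

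Let $F\in\Hom(M,G)$ with $F(c)\ne1$, and let $y\in Z(F(c))$. For a generator $g$, only finitely many translates meet $[o,go]$ in an arc of non-zero weight. List them in order as $u_1\Lambda,\dots,u_r\Lambda$, with weights $k_1,\dots,k_r$, and put
\[
F'(g)=\Big(\prod_{i=1}^rF(u_i)\,y^{k_i}F(u_i)^{-1}\Big)F(g).
\]
This does not depend on the choice of the $u_i$, because the stabiliser of $\Lambda$ centralises $c$. The map $F'$ satisfies each relation. Indeed, a non-exceptional translate meets two sides of the tripod in the same arc, if it contributes at all, and the weights on the exceptional translate add correctly. So $F'\in\Hom(M,G)$.

Clearly $F'=F$ on $A$, and $F'(t)=y^mF(t)$. If a generator $b$ of $B$ does not commute with $c$, then $[o,bo]$ consists of $e$ followed by $be$ reversed, so $F'(b)=y^mF(b)y^{-m}$. The same formula holds if $b$ commutes with $c$, since then $b$ fixes $o$ and $F(b)$ commutes with $y$. Thus $F'\iota=(F\iota)_{y^m}$, which proves the first assertion.

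For the second, let $c$ be hyperbolic in a member of $\cS$ with maximal abelian edge group $C'\ni c'$, and consider the cone for that member. Its Bass--Serre tree maps to the cone, and distinct edges go into distinct translates of $\Lambda_{c'}$. So the map is an embedding, and the axis of $c$ is tiled by unit arcs, which are its intersections with $M$-translates of $\Lambda_{c'}$. The centraliser of $c$ in $M$ preserves this tiling. It acts faithfully on the axis, since otherwise $c$ would lie in a conjugate of $C'$ by Lemma \ref{l:cone}. Hence this centraliser is cyclic.

Returning to the first cone, the stabiliser of $\Lambda$ therefore fixes $\Lambda$ pointwise. The translates of $e$ meet each $[o,go]$ in arcs of finite total length. So, for almost every $\xi\in e$, the orbit $M\xi$ avoids $o$ and meets each $[o,go]$ in a finite set. Define the weight of an arc to be the signed number of points of $M\xi$ on it, and repeat the construction. This time $e$ has weight $1$.
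\end{proof}

\begin{lemma}\label{l:finite}
Given $\iota:L\to M$ and a splitting, there are finitely many adapted quotients $M_i$ of $M$ with the following property. For each $f\in\Hom(L,G)$ and all sufficiently large $k$, if $f\tau^k\in D_M$ then $f\tau^k\in\bigcup_iD_{M_i}$.
\end{lemma}

\begin{proof}
Enumerate the adapted quotients as $M_1,M_2,\dots$. If the lemma fails, then there are $f_n$ and $k_n$ with $f_n\tau^{k_n}\in D_M\setminus\bigcup_{i\le n}D_{M_i}$, where $k_n$ exceeds $n$ times the lengths of the $f_n$-images of the generators of $L$. By Proposition \ref{p:lin}, choose $F_n\in\Hom(M,G)$ extending $f_n\tau^{k_n}$, of length linearly bounded by that of $f_n\tau^{k_n}$. The image of $(F_n):M\to\sG$ is adapted, so it is some $M_i$. Almost all $F_n$ factor through $M_i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:inv}]
Write $D=\bigcup_{M\in\mathcal M}D_M$. Take a member of $\cS$, and replace each $M\in\mathcal M$ that is not adapted to it by the quotients from Lemma \ref{l:finite}. These are proper quotients. Repeat this, cycling through $\cS$. By the chain condition and K\"onig's lemma, we reach a finite family whose members are adapted to all of $\cS$.

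Let $m$ be a common multiple of the integers given by Lemma \ref{l:deform} for all the adapted groups encountered. An $m$-orbit that is contained in $\bigcup D_M$ before a replacement is still contained in it afterwards. Indeed, if $f$ lies in the orbit and $k$ is large, then $f\tau^{mk}\in D_M$ for some adapted $M$ in the new family, and so $f\in D_M$.

Let $D_1\subset D$ be the union of the final sets $D_M$ for which $\iota$ is injective. It is a union of $m$-orbits, by Lemma \ref{l:deform}. For each of the other final groups choose a non-trivial element of $\ker\iota$, and let $E$ be the set of homomorphisms that kill one of these elements. Let $E'$ be the set of $f$ such that $f\alpha\in E$ for every $\alpha$ in the group generated by the $m$th powers of the Dehn twists of $\cS$. Then $E'$ is Zariski closed, so it is a finite union of varieties and is Diophantine. By the big powers property it is invariant under all twists along members of $\cS$.

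Put $D'=D_1\cup E'$. An orbit contained in $D$ is contained in $D_1\cup E$, so it lies in $D_1$ or in $E'$. Finally, no member of ${}^*E'$ is injective.
\end{proof}

\section{Elements computable in linear time}\label{s:comp}

Fix a sequence $(p_n)$ of tuples of words, defining a tuple $p$ in $\sG$. Let $K$ be the set of elements $(\mathcal A(p_n))$ of $\sG$, where $\mathcal A$ ranges over the linear time algorithms that output a word. Then $K$ is a subgroup containing $G$ and $p$, and it is closed under linear time operations. Note that an element lies in $K$ as soon as it is one of finitely many candidates computed in linear time. In particular, any point close to $K$ lies in $K$.

For a subgroup $K'$, a \emph{$K'$-segment} is a geodesic with endpoints in $K'$. Two geodesics of length $O(\sigma)$, with $\sigma$ infinite, \emph{overlap at scale $\sigma$} if they fellow travel, at finite distance, for a length $\asymp\sigma$.

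\subsection{Finding overlaps}

We use two results from \cite{EH}; see also \cite[Sections 2 and 3]{BH}. Shortlex normal forms can be computed in linear time, by an algorithm of Shapiro. Also, given $u\ne1$, one can compute in linear time words $a$ and $y$ such that all powers of $y$ are geodesic and $\langle aya^{-1}\rangle$ has bounded index in $Z(u)$. If this index is $j$, then the primitive root of $y$ is close to the prefix of $y$ of length $\lfloor|y|/j\rfloor$. So $K$ contains the primitive roots of its elements.

Consider the following properties of a subgroup $K'\ge G$.
\begin{itemize}
\item[(M)] Any three points of $K'$ have a median in $K'$, that is, a point close to all three sides of their triangle.
\item[(P)] If $\rho\in K'$ is primitive, $q,q'\in K'$ are close to its axis and $k\ge1$ is standard, then $d(z^kq,q')=O(\ell(\rho))$ for some $z\in Z(\rho)\cap K'$.
\end{itemize}
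The group $K$ has both properties. A median is a prefix of a side, whose length is a Gromov product. For (P), take $z=ay^ea^{-1}$ with $e=\pm\lfloor d(q,q')/(k|y|)\rfloor$.

Property (M) implies that the projection of $q\in K'$ to the axis of $1\neq u\in K'$ lies in $K'$, since it is a median of $q$, $u^Nq$ and $u^{-N}q$ for large standard $N$. Property (P), with $q'=w^kq$, shows that $w\in Z(\rho)$ and $w^k\in K'$ imply $w\in K'$.

\begin{lemma}\label{l:match}
Let $I,I'$ be $K$-segments, and suppose that $gI$ and $I'$ overlap at scale $\sigma$. Then $g\in K$, or $g\in Z(\rho)K$ for some primitive $\rho\in K$. Also, if a $K$-segment of length $O(\sigma)$ follows the axis of a primitive $\rho'\in\sG$ for a length $\asymp\sigma\gg\ell(\rho')$, then $\rho'\in K$.
\end{lemma}

\begin{proof}
We may assume that $I$ and $I'$ start at $1$, are labelled by shortlex words $w$ and $w'$, and run in the same direction along the overlap. Cut $w$ at standard rational proportions of its length to write $w=w_0vw_1$, where $v$ lies in the overlap and $|v|\asymp\sigma$. Then $gw_0=w_0's$ for some prefix $w_0'$ of $w'$ and some $s\in G$. For a suitable $s'\in G$, the shortlex form $v'$ of $svs'$ occurs in $w'$ immediately after $w_0'$.

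Choose an interval of positions in $w'$, again defined by rational proportions, which has length at most $|v'|/2$ and contains $|w_0'|$. The Knuth--Morris--Pratt algorithm lists the occurrences of $v'$ that start in this interval. If their number is finite, then $w_0'\in K$, and so $g\in K$.

Otherwise, by the Fine--Wilf periodicity lemma, their starting positions form an arithmetic progression whose difference is the least period of $v'$, and this period is $\ll\sigma$. Let $r$ be the prefix of $v'$ of that length, and let $w''$ be the prefix of $w'$ preceding the first listed occurrence. Then $w_0'=w''r^e$ for some $e\in{}^*\mathbb Z$. So $g\in Z(\rho)K$, where $\rho\in K$ is the primitive root of $w''rw''^{-1}$.

For the second statement, apply this argument with $g=\rho'$ and $I=I'$, choosing $v$ along the axis of $\rho'$. In the first case $\rho'\in K$. In the second, the axes of $\rho$ and $\rho'$ fellow travel for infinitely many periods of each, so $\rho'=\rho^{\pm1}$.
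\end{proof}

\subsection{Adjoining unknown exponents}

A \emph{tower} is a finite sequence $K=K_0\le\dots\le K_r$ with $K_{i+1}=\langle K_i,Z(\rho_i)\rangle$, where $\rho_i\in K_i$ is primitive. Let $\hK$ be the union of all towers. Two towers can be concatenated, so $\hK$ is a group.

\begin{lemma}\label{l:tower}
In a tower, each $K_i$ satisfies {\rm(M)} and {\rm(P)}, and $K_{i+1}$ is the amalgam of $K_i$ and $Z(\rho_i)$ over their intersection. Every $K_i$-segment can be cut, at points of $K_i$ close to it, into finitely many pieces. Each piece is a $K_i$-translate either of a $K$-segment, or of a segment of length $\gg\ell(\rho_j)$ along the axis of some $\rho_j$ with $j<i$.
\end{lemma}

\begin{proof}
We use induction on $i$. Write $\rho=\rho_i$, $Z=Z(\rho)$ and $Z'=Z\cap K_i$. After conjugating $\rho$ in $K_i$, its axis $A$ passes close to $1$. Consider a reduced word $w=k_0z_1k_1\cdots z_sk_s$ in the amalgam, with $s\ge1$, $z_j\in Z\setminus Z'$, $k_j\in K_i$, and $k_j\notin Z$ for $0<j<s$. Put $g_j=k_0z_1\cdots k_{j-1}$ and $A_j=g_jA$ for $1\le j\le s$, and put $A_0=\{1\}$ and $A_{s+1}=\{w\}$.

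The projections of $A_{j-1}$ and $A_{j+1}$ to $A_j$ have diameter $O(\ell(\rho))$. By (M) and (P), they lie within $O(\ell(\rho))$ of $g_jZ'$ and $g_jz_jZ'$ respectively. Since $z_j\notin Z'$ and $\rho\in Z'$, the distance between them is $\gg\ell(\rho)$. The usual local-to-global argument shows that $[1,w]$ follows $A_1,\dots,A_s$ in order, between these projections, apart from lengths $O(\ell(\rho))$ at the ends. So it passes close to points of $g_1Z',g_1z_1Z',g_2Z',\dots,g_sz_sZ'$ in turn. Thus $w\ne1$, and these points cut $[1,w]$ into translates of $K_i$-segments and long segments of axes. This proves the assertions about the amalgam and the pieces.

To prove (M) for $w_1,w_2,w_3\in K_{i+1}$, use induction on the sum of the distances between the vertices $w_jK_i$ in the Bass--Serre tree. If these vertices coincide, use (M) for $K_i$. Otherwise one of them, say $w_1K_i$, is an extremal vertex of their convex hull and differs from the other two. Then $[w_1,w_2]$ and $[w_1,w_3]$ have the same first axis. If they follow it in opposite directions, the projection of $w_1$ to this axis is a median. If they follow it in the same direction, replace $w_1$ by the nearer of the two cutting points at which they leave it. This preserves the median and reduces the sum.

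It suffices to prove (P) when $[q,q']$ is a single piece whose length is infinitely larger than $\ell(\rho')$, where $\rho'$ is the primitive element concerned. After translating, either the piece is a $K$-segment, so that $\rho'\in K$ by Lemma \ref{l:match} and (P) for $K$ applies, or $\rho'=\rho_j^{\pm1}$, so that all of $Z(\rho')$ is available.
\end{proof}

\begin{proposition}\label{p:hat}
If $I,I'$ are $\hK$-segments and $gI$ overlaps $I'$ at some scale, then $g\in\hK$. The subgroup $\hK$ is malnormal in $\sG$.
\end{proposition}

\begin{proof}
We prove the first statement for $K_r$-segments by induction on $r$. Observe first that the statement for $K_r$ has this consequence:
\begin{itemize}
\item[$(\ddagger)$] if $\rho$ and $\rho'=g\rho g^{-1}$ are primitive elements of $K_r$, then $g\in\hK$.
\end{itemize}
Indeed, take $q,q'\in K_r$ close to their axes, and $z\in Z(\rho)\le\hK$ with $d(gzq,q')\le\ell(\rho)+O(1)$. If $\ell(\rho)$ is finite then $gz\in K_r$. Otherwise $gz[\rho^{-2}q,\rho^2q]$ overlaps $[\rho'^{-2}q',\rho'^2q']$ at scale $\ell(\rho)$, so $gz\in\hK$.

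Now cut $I$ and $I'$ into pieces. Two of the pieces overlap at the given scale $\sigma$, and after multiplying $g$ on both sides by elements of $\hK$ we may ignore the translations. If both are $K$-segments, Lemma \ref{l:match} applies. Otherwise the overlap follows an axis with period $\ll\sigma$. By the second part of Lemma \ref{l:match}, $g$ then conjugates one primitive element of $K_{r-1}$ to another, and $(\ddagger)$ for $K_{r-1}$ applies.

Finally, let $1\ne u\in\hK$ have primitive root $\rho$, and let $q\in\hK$ be close to its axis. If $\ell(u)$ is finite then $q^{-1}\rho q\in G$. Otherwise $[q,u^2q]$ overlaps its translate by $\rho$. In either case $\rho\in\hK$. Malnormality now follows from $(\ddagger)$.
\end{proof}

\section{Finding solutions}\label{s:main}

Assume from now on that $p$ includes the generators of $G$, and let $P=\langle p\rangle$. Suppose that certain limit groups containing $P$ have been designated \emph{good}, subject to the following conditions.
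\begin{itemize}
\item[(G1)] A limit group that contains a good group is good.
\item[(G2)] If $L_1*L_2$ is good and $P\le L_1$, then $L_1$ is good.
\item[(G3)] If $L$ is good and $\cS$ is a finite set of splittings of $L$, then there is a standard $m\geq 1$ such that $h(L)$ is good for every $h$ in the internal $m$-orbit of the inclusion.
\end{itemize}

\begin{proposition}\label{p:main}
If there is a good group, then there is a good subgroup of $K$.
\end{proposition}

The proof occupies the next three subsections. Call a homomorphism to $\sG$ \emph{good} if it fixes $P$ and has good image. By the chain condition, we may fix a good group $L$ all of whose good homomorphisms are injective. By (G2), $L$ is freely indecomposable relative to $P$.

\subsection{Shortening a vertex group}

Let $H$ be a finitely generated non-abelian vertex group in a finite graph of groups decomposition of $L$, with $P$ contained in another vertex group. Let $\cP$ be the family of incident edge groups, which need not be abelian or finitely generated. A splitting of $H$ relative to $\cP$ extends to a splitting of $L$ relative to $P$, and twisting along it changes each of the other vertex groups only by conjugation. In particular, $H$ is freely indecomposable relative to $\cP$.

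Also, $H$ has no decomposition \eqref{e:ab} relative to $\cP$ with $k\ge2$. For each generator of $\mathbb Z^k$ is a stable letter, so $m$-moves could turn these generators into standard powers of a single primitive element. By (G3), this would give a good homomorphism that is not injective.

Consider the canonical abelian JSJ decomposition $J$ of $H$ relative to $\cP$ \cite[Theorem 9.5]{GL}. It has a common refinement with every abelian splitting relative to $\cP$, and each of its vertex groups is abelian, a quadratically hanging surface group, or elliptic in all such splittings. By the preceding paragraph, the incident groups at an abelian vertex span a subgroup of corank at most one. Where the corank is one, refine $J$ by the corresponding HNN edge. Call a simple closed curve \emph{generic} if it is two-sided and essential, and does not bound a M\"obius band. Cut each once-punctured Klein bottle in $J$ along its unique generic curve.

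Up to inner automorphisms, every Dehn twist of $H$ relative to $\cP$ is now either a product of commuting twists about edges of $J$, or a power of the twist about a generic curve in a surface of $J$. In these surfaces every generic curve has maximal abelian group and crosses another generic curve, and the group generated by the twists is finitely generated. Let $\cS$ consist of the extensions to $L$ of the splittings given by the edges of $J$, by finitely many curves whose twists generate, and by curves that cross these. Then, for every $m$, the following operations on the restriction to $H$ can be achieved by $m$-moves, up to conjugation:
\begin{itemize}
\item composing with $\tau^{mk}$, for any $k$ and any Dehn twist $\tau$ of $H$ relative to $\cP$;
\item composing with any product of twists in the surfaces of $J$.
\end{itemize}

\begin{lemma}\label{l:short}
Let $h$ be good. Enumerate the non-trivial elements of the members of $\cP$ as $u_1,u_2,\dots$, and let $w_i$ be a geodesic word for a conjugate of $h(u_i)$. Put $W_i=\{w_1,\dots,w_i\}$. Then there are a good homomorphism $h'$ obtained from $h$ by twists along $\cS$, a standard $i$ and a point $o$ such that $d_{W_i}(o,h'(g)o)$ is finite for all $g\in H$.
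\end{lemma}

\begin{proof}
Take $m$ from (G3), and extend $(w_i)$ to an internal sequence by saturation. Let $\lambda_i$ be the minimum of $\sum_s d_{W_i}(o,h'(s)o)$ over all points $o$ and all $h'$ in the internal $m$-orbit of $h$, where $s$ runs through generators of $H$. We show that $\lambda_i$ is finite for every infinite $i$. The internal condition $\lambda_i<i$ then holds for some standard $i$, which proves the lemma.

Suppose that $i$ and $\lambda_i$ are both infinite, and let $h'$ and $o$ attain the minimum. Then $h'$ is injective, and $H$ acts without a fixed point on the cone for $W_i$ at scale $\lambda_i$. By minimality, $o$ lies in the minimal subtree $T$. Every $u_j$ is elliptic, since it has a conjugate of $d_{W_i}$-length $1$. So every finitely generated subgroup of a member of $\cP$ is elliptic. Abelian members are finitely generated, and a non-abelian group fixes at most one point, so every member of $\cP$ is elliptic. Hence Case 2 of Lemma \ref{l:rips} holds, and there are no axial components.

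Suppose that there is a surface component. Its surface is a subsurface of one in $J$. By \cite[Section 5]{RS94}, some product of its Dehn twists shortens each segment $[o,so]$ that meets a translate of the component in an arc, and preserves the lengths of the others. This statement concerns only the tree $T$, and it contradicts the minimality of $h'$.

Otherwise $T$ is simplicial. Choose an edge $e$ and $c\ne1$ fixing it, and let $\tau$ be the corresponding Dehn twist. The orbit of a point of the axis of $h'(c)$ under the internal powers of $h'(c)^m$ has gaps $\ll\lambda_i$. So some power $h'(c)^{mk}$ translates $\Lambda_{h'(c)}$ so as to take the terminal point of $e$ to its initial point. The tree obtained from $T$ by collapsing the translates of $e$ then has a $1$-Lipschitz map to the cone, equivariant for $h'\tau^{mk}$. So $h'\tau^{mk}$ is shorter than $h'$, which is again a contradiction.
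\end{proof}

\subsection{Passing to a smaller scale}

Given a good homomorphism $h$, call a subgroup of $L$ \emph{known} if its image is conjugate into $\hK$. We maintain a good $h$ and a finite graph of groups decomposition of $L$, in which $P$ is a vertex group, all edge groups are non-trivial and known, and all unknown vertex groups are finitely generated. We start with $L=P*_PL$.

Let $H$ be an unknown vertex group. It is non-abelian, because it contains a non-trivial known subgroup and $\hK$ is malnormal. Apply Lemma \ref{l:short}, using (M) to choose each $w_j$ in $\hK$, of length $\ell(h(u_j))+O(1)$. Replace $h$ by $h'$, which leaves the edge groups and the known vertex groups known, and identify $H$ with its image.

Let $\sigma$ be the greatest length of a word in $W_i$. The generators of $H$ move $o$ by $O(\sigma)$. If $\sigma$ is finite, then $H$ is now conjugate into $G$, so it is known. Suppose that $\sigma$ is infinite. Some element $u$ of an incident edge group has $\ell(u)\asymp\sigma$, so $H$ acts without a fixed point on the ordinary cone at scale $\sigma$ based at $o$. Let $T$ be the minimal subtree.

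For each coset $g\hK$, let its \emph{trace} be the closed convex hull of the image of its points in the cone. By Proposition \ref{p:hat}, the traces of distinct cosets share at most a point. The path from $o$ to $so$ provided by Lemma \ref{l:short} consists of finitely many generators and subwords of words in $W_i$. Each such subword lies in a translate of a $\hK$-segment of length at most $\sigma$. So every arc of $T$ is covered by finitely many traces.

The non-degenerate intersections of traces with $T$ therefore form an $H$-invariant transverse covering in the sense of \cite[Section 4]{Gu04}. Its \emph{skeleton} is a minimal simplicial $H$-tree. It has a vertex for each subtree in the covering and for each point lying in two of the subtrees, and its edges record incidence. The stabiliser of a subtree preserves the corresponding coset $g\hK$, so it is known. Hence the edge stabilisers are known.

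Each $Q\in\cP$ is elliptic in the skeleton. This is clear if $Q$ fixes a point of $T$. Otherwise, write $Q\le g\hK g^{-1}$. By (M) and malnormality, the axis of a hyperbolic element of $Q$ lies in the trace of $g\hK$, so this trace gives a vertex fixed by $Q$.

We may thus refine the decomposition of $L$ at $H$ by the skeleton. The new edge groups are non-trivial, since $H$ is freely indecomposable relative to $\cP$. The new unknown vertex groups are point stabilisers, which are finitely generated by Lemma \ref{l:rips}. All their elements satisfy $\ell\ll\sigma$.

Repeat this step as long as there is an unknown vertex group. Suppose that the process does not stop. By K\"onig's lemma there is an infinite sequence of vertex groups, each produced by refining the previous one, with associated elements $v_1,v_2,\dots$ playing the role of $u$. The conjugacy classes of the images of elements of edge groups never change, so the corresponding scales satisfy $\sigma_1\gg\sigma_2\gg\cdots$. Any finite number of the values $\ell(h(v_j))\asymp\sigma_j$ are attained by a single homomorphism $L\to\sG$. By saturation, some homomorphism attains all of them. This contradicts Proposition \ref{p:scales}.

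So eventually every vertex group is known. Edge groups are non-trivial and $\hK$ is malnormal, so the stabilisers of adjacent vertices of the Bass--Serre tree map into the same conjugate of $\hK$. Since $P\le\hK$, this conjugate is $\hK$ itself. Every element of $h(L)$ therefore conjugates $P$ into $\hK$, and so $h(L)\le\hK$.

\subsection{Removing the exponents}

We now have a good subgroup of the top group $K_r$ of some tower. Suppose that $r>0$, and write $\rho=\rho_{r-1}$ and $Z=Z(\rho)$. By Lemma \ref{l:tower} and (G1), we may enlarge the good group to one of the form $L'*_CB$. Here $L'\le K_{r-1}$ is finitely generated and contains $P$ and $\rho$, the group $B\le Z$ is finitely generated, and $C=L'\cap Z=B\cap K_{r-1}$.

By (P), the quotient $B/C$ is torsion-free, so $B=C\times\langle t_1,\dots,t_k\rangle$ with the $t_j$ independent. Each $t_j$ is the stable letter of a splitting whose edge group contains $\rho$. Using $m$-moves, we can replace each $t_j$ by $\rho^{e_j}$ with $0\le e_j<m$. The image of the resulting homomorphism is $L'$, which is therefore good by (G3). Induction on $r$ completes the proof of Proposition \ref{p:main}.

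\subsection{Proofs of the theorems}

The generators of $G$ may be treated as additional entries of the input, so that formulas contain no constants.

\emph{Systems of equations.} Fix a system $U(p,x)$, and enumerate the linear time algorithms that output a tuple of the same length as $x$ as $\mathcal A_1,\mathcal A_2,\dots$. We claim that there is $N$ such that, on every input for which $U$ has a solution, one of $\mathcal A_1,\dots,\mathcal A_N$ outputs a solution.

If not, then for each $n$ choose a solvable input $p_n$ on which the first $n$ algorithms fail. Call a limit group containing $P$ good if it contains a solution of $U(p,x)$. Good groups exist, and (G1)--(G3) hold because homomorphisms fixing $P$ take solutions to solutions. By Proposition \ref{p:main} there is a solution in $K$. So a single $\mathcal A_i$ succeeds on infinitely many $p_n$, which is a contradiction.

Running $\mathcal A_1,\dots,\mathcal A_N$ and checking their outputs therefore finds a solution of $U$ in linear time, whenever there is one. In particular, every Diophantine formula can be decided in linear time.

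\emph{Theorem 1.} By Proposition \ref{p:qe}, we may assume that $\varphi(p)$ is $\exists x\,(U(p,x)\wedge\neg D(p,x))$. Consider pairs $(U',D')$ consisting of a system of equations and a finite union of Diophantine conditions in $p$ and any tuple $x'$. Call such a pair \emph{sound} if $U'(p,x')\wedge\neg D'(p,x')$ implies $\varphi(p)$ for all tuples in $G$. A \emph{test} consists of a sound pair and a linear time algorithm $\mathcal A$. It accepts an input $q$ if $U'(q,\mathcal A(q))\wedge\neg D'(q,\mathcal A(q))$ holds. Each test runs in linear time and accepts only tuples that satisfy $\varphi$. So it suffices to show that finitely many tests together accept all inputs satisfying $\varphi$.

If not, enumerate the tests, and choose $p_n$ satisfying $\varphi$ and rejected by the first $n$ of them. Call a limit group containing $P$ good if it contains a tuple $x'$ with $U'(p,x')\wedge\neg D'(p,x')$ for some sound pair. Good groups exist because $(U,D)$ is sound, and (G1) is clear. By adding variables and equations, we may always assume that $(p,x')$ generates the good group $L$, and that $U'$ defines $\Hom(L,G)$. Thus the inclusion of $L$ lies outside ${}^*D'$, and every $f\in\Hom(L,G)\setminus D'$ satisfies $\varphi(f(p))$.

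To prove (G2), let $L=L_1*L_2$. By Proposition \ref{p:eq}, there are $g_1,\dots,g_r\in\Hom(L_2,G)$ such that, if $(f,g_j)\in D'$ for all $j$, then $(f,g)\in D'$ for all $g\in\Hom(L_2,G)$. The same holds over $\sG$. So the inclusion of $L_1$, together with some $g_j$, defines a homomorphism outside ${}^*D'$. Its image is $L_1$, because $G\le L_1$.

To prove (G3), apply Proposition \ref{p:inv} to $D'$, obtaining $m$ and $D''$. If $f\notin D''$, then some member of the $m$-orbit of $f$ lies outside $D'$, and it agrees with $f$ on $p$. So $(U',D'')$ is sound. The inclusion of $L$ is injective, so it lies outside ${}^*D''$, and hence so does its whole internal $m$-orbit.

Proposition \ref{p:main} now gives a good subgroup of $K$. This is a test that accepts infinitely many $p_n$, which is a contradiction. Theorem 1 is proved.

\emph{Theorem 2.} Bucket sort the tuples $a_i$ into order of increasing length, and scan them while maintaining a sublist $I$, which is initially empty. On reaching $a_i$, decide whether
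\[
\forall x\,\Big(\bigwedge_{j\in I}\theta(x,a_j)\ \Rightarrow\ \theta(x,a_i)\Big),
\]
and add $i$ to $I$ if this is false. By Proposition \ref{p:eq}, the size of $I$ stays bounded, so only finitely many formulas occur. By Theorem 1, the step takes time $O(1+|a_i|)$, since the earlier tuples are no longer than $a_i$.

The final sublist has the same common solutions as the whole list. It defines one of finitely many fixed systems of equations, which we solve in linear time as above. This proves Theorem 2.

\begin{thebibliography}{99}
\bibitem{BrH} M.\,R. Bridson and J. Howie, Conjugacy of finite subsets in hyperbolic groups, \emph{Internat. J. Algebra Comput.} 15 (2005).
\bibitem{BH} D.\,J. Buckley and D.\,F. Holt, The conjugacy problem in hyperbolic groups for finite lists of group elements, \emph{Internat. J. Algebra Comput.} 23 (2013).
\bibitem{CG} J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology, \emph{Topology} 25 (1986).
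\bibitem{CE} L. Ciobanu and M. Elder, The complexity of solution sets to equations in hyperbolic groups, \emph{Israel J. Math.} 245 (2021).
\bibitem{De} C. Debruille, Elementarily bounded groups, arXiv:2612.32379.
\bibitem{EH} D.\,B.\,A. Epstein and D.\,F. Holt, The linearity of the conjugacy problem in word-hyperbolic groups, \emph{Internat. J. Algebra Comput.} 16 (2006).
\bibitem{Gu04} V. Guirardel, Limit groups and groups acting freely on $\mathbb R^n$-trees, \emph{Geom. Topol.} 8 (2004).
\bibitem{Gu08} V. Guirardel, Actions of finitely generated groups on $\mathbb R$-trees, \emph{Ann. Inst. Fourier} 58 (2008).
\bibitem{GL} V. Guirardel and G. Levitt, JSJ decompositions of groups, \emph{Ast\'erisque} 395 (2017).
\bibitem{KR} I. Kapovich and K. Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem{KMTV} O. Kharlampovich, A. Mohajeri, A. Taam and A. Vdovina, Quadratic equations in hyperbolic groups are NP-complete, \emph{Trans. Amer. Math. Soc.} 369 (2017).
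\bibitem{KM05} O. Kharlampovich and A. Myasnikov, Implicit function theorem over free groups, \emph{J. Algebra} 290 (2005).
\bibitem{KM13} O. Kharlampovich and A. Myasnikov, Definable sets in a hyperbolic group, \emph{Internat. J. Algebra Comput.} 23 (2013); arXiv:1111.0577.
\bibitem{KMd} O. Kharlampovich and A. Myasnikov, Decidability of the elementary theory of a torsion-free hyperbolic group, arXiv:1303.0760.
\bibitem{Ol} A.\,Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993).
\bibitem{RS94} E. Rips and Z. Sela, Structure and rigidity in hyperbolic groups I, \emph{Geom. Funct. Anal.} 4 (1994).
\bibitem{RS95} E. Rips and Z. Sela, Canonical representatives and equations in hyperbolic groups, \emph{Invent. Math.} 120 (1995).
\bibitem{Se2} Z. Sela, Diophantine geometry over groups II: completions, closures and formal solutions, \emph{Israel J. Math.} 134 (2003).
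\bibitem{Se7} Z. Sela, Diophantine geometry over groups VII: the elementary theory of a hyperbolic group, \emph{Proc. London Math. Soc.} 99 (2009).
\bibitem{Se8} Z. Sela, Diophantine geometry over groups VIII: stability, \emph{Ann. of Math.} 177 (2013).
\bibitem{Se9} Z. Sela, Diophantine geometry over groups IX: envelopes and imaginaries, arXiv:0909.0774.
\bibitem{We} R. Weidmann, On accessibility of finitely generated groups, \emph{Q. J. Math.} 63 (2012).
\bibitem{WR} R. Weidmann and C. Reinfeldt, Makanin--Razborov diagrams for hyperbolic groups, \emph{Ann. Math. Blaise Pascal} 26 (2019).
\end{thebibliography}

\end{document}
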